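\documentclass[12pt]{article}
\usepackage{latexsym,amsfonts,amsmath,amssymb,hyperref}

\newcommand{\EE}{\mbox{\bf E}\,}
\newcommand{\PP}{\mbox{\bf P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\G}{{\cal G}}
\newcommand{\no}{\noindent}
\def\eps{\varepsilon}
\def\sem{\setminus}
\def\lin{\overline}
\def\vphi{\varphi}
\DeclareMathOperator{\sign}{sign}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Proposition}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}
\title{\bf Loop-Erasure and Duality of Chordal SLE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $\kappa>4$ the loops of an SLE$(\kappa)$ trace can be erased in chronological order, starting from its tip. The erasure at resolution $\delta$ converges in probability, as $\delta\to0$, to a simple curve of dimension $1+2/\kappa$. This curve is read off from the zeros of a singular one-dimensional diffusion driven by the reversed driving function. For SLE$(\kappa;\rho_+,\rho_-)$ traces that avoid the boundary we find its law exactly. It is an SLE$(16/\kappa;\rho'_+,\rho'_-)$ trace whose weights are the averages of those of the two boundaries of the hull. So duality governs the loop-erasure as well as the boundary.
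\end{abstract}

\section{Introduction}
Duplantier's duality says that the boundary of an SLE$(\kappa)$ hull, $\kappa>4$, is a curve of type SLE$(\kappa')$, where $\kappa'=16/\kappa$. Precise versions were proved by Zhan \cite{duality,dualityII} and Dub\'edat \cite{Dubedat}. Our starting point is the following one, Theorem 5.2 in \cite{dualityII}. Throughout, $W(z)=1/\lin z$.

\begin{Proposition}\label{boundary}
Let $\kappa>4$ and $C_r,C_l\ge1/2$. Let $K(\infty)$ be the union of the hulls of a chordal SLE$(\kappa;C_r(\kappa-4),C_l(\kappa-4))$ process started from $(0;0^+,0^-)$. The images under $W$ of its right and left boundaries are distributed as the chordal traces
$$\mbox{SLE}\big(\kappa';(1-C_r)(\kappa'-4),(\tfrac12-C_l)(\kappa'-4)\big),$$
$$\mbox{SLE}\big(\kappa';(\tfrac12-C_r)(\kappa'-4),(1-C_l)(\kappa'-4)\big),$$
respectively, started from $(0;0^+,0^-)$.
\end{Proposition}

Taking a boundary is one way to extract a simple curve from a curve with loops. The other classical way is to erase the loops in order. The two operations are quite different for a planar random walk: they lead to SLE$(8/3)$ and to SLE$(2)$. The aim of this paper is to carry out the second operation on SLE itself.

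For a lattice path, the loop-erasure of the time-reversal is obtained by repeating one move: go back one step, and jump to the first visit of the site reached. We do the same to a trace $\gamma$, with steps of capacity time $\delta$. Fix $T>0$ and let $t_0=T$. Given $t_j$, let
$$P_j=\gamma([(t_j-\delta)\vee0,t_j]).$$
If $P_j$ meets $\R$, stop. Otherwise let
\begin{equation}\label{rule}
t_{j+1}=\min\{t:\gamma(t)\in P_j\}.
\end{equation}
For $0\le t\le T$ let $\eta_T^\delta(t)=\gamma(t_j)$, where $t_j$ is the smallest of these times that is at least $t$. We call $\eta^\delta_T$ the $\delta$-erasure of $\gamma([0,T])$.

It is not clear that a limit exists. The trace has loops of all sizes on both sides, and it contains a continuum of simple curves whose points it visits in order, the two boundaries among them. So no topological property singles out a limit. The decisions made in (\ref{rule}) at scale $\delta$ might keep their influence as $\delta\to0$. Our main theorem shows that they do not.

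\begin{Theorem}\label{main}
Let $\kappa>4$ and $C_r,C_l\ge1/2$. Let $\gamma$ be a chordal SLE$(\kappa;C_r(\kappa-4),C_l(\kappa-4))$ trace started from $(0;0^+,0^-)$.
\begin{enumerate}
\item[(i)] As $\delta\to0$, $\eta^\delta_T$ converges uniformly, in probability, to a continuous curve $\eta_T$.
\item[(ii)] As $T\to\infty$, $\eta_T$ converges locally uniformly, in probability, to a monotone parametrization $\eta_\infty$ of a simple curve from $0$ to $\infty$.
\item[(iii)] The image of $W(\eta_\infty)$ is distributed as the image of a chordal
$$\mbox{SLE}\big(\kappa';(\tfrac34-C_r)(\kappa'-4),(\tfrac34-C_l)(\kappa'-4)\big)$$
trace started from $(0;0^+,0^-)$.
\end{enumerate}
\end{Theorem}

Since the convergence is in probability, the loop-erasure is a function of $\gamma$. The next theorem treats standard SLE and gives this function explicitly.

\begin{Theorem}\label{standard}
Let $\gamma$ be a standard chordal SLE$(\kappa)$ trace, $\kappa>4$, with driving function $\xi$. Fix $T>0$ and let $B(r)=\xi(T)-\xi(T-r)$. Let $U$ be the unique solution of
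\begin{equation}\label{SDE}
dU=\Big(1+\frac4\kappa\Big)|U|^{4/(\kappa+4)}\,dB
\end{equation}
that starts from $0$ and spends zero time at $0$. Let $Z=\{t\in[0,T]:U(T-t)=0\}$. Then $\eta_T^\delta$ converges uniformly, in probability, to
$$\eta_T(t)=\gamma\big(\min(Z\cap[t,T])\big).$$
Almost surely $\eta_T$ is a monotone parametrization of a simple curve from a point of $\R$ to $\gamma(T)$, and every non-degenerate subarc has Hausdorff dimension $1+2/\kappa$.
\end{Theorem}

In Section \ref{Preliminary} we collect the known results that we need. In Section \ref{Erasure} we show that the times $t_j$ form a renewal process for the reversed driving function, and we derive (\ref{SDE}) as its limit. In Section \ref{Middle} we take the flow line of the Gaussian free field that runs midway between the two boundaries of $\gamma$, and record where it enters each hull. We prove that this record also solves (\ref{SDE}). The main step is to show that the flow line forgets everything about its past except its entrance point. In Section \ref{Duality} we combine the two descriptions.

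The question comes from Kennedy \cite{Kennedy}, who erased the near-loops of the percolation exploration path. His simulations indicate a conformally invariant limit of dimension $4/3$ that is not SLE$(8/3)$. Our theorems with $\kappa=6$ prove a continuum version of this picture and identify the curve. They do not prove his conjecture on the lattice, because we erase at a scale measured by capacity after the scaling limit has been taken.

The closest rigorous work is the imaginary geometry of Miller and Sheffield \cite{IG1,IG4}. It shows that $\gamma$ contains the flow lines of all angles between those of its boundaries, and we rely on it. Flow lines have been described by skew Brownian motions driven by quantum boundary lengths; see Gwynne, Holden and Sun \cite{GHS} and Borga \cite{Borga}. Theorem \ref{flowSDE} below is an analogue in which the noise is the Loewner driving function. Uniqueness for (\ref{SDE}) is due to Bass, Burdzy and Chen \cite{BBC}. For loop-erasure of Brownian motion, see \cite{LEBM,BS}.

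\section{Preliminary}\label{Preliminary}
From now on $\kappa>4$, and
$$\nu=1+\frac4\kappa\in(1,2),\qquad \alpha=\frac4{\kappa+4}\in\Big(0,\frac12\Big),\qquad S(x)=\sign(x)|x|^\nu.$$

Let $\vphi(t,\cdot)$ and $K(t)$ be the chordal Loewner maps and hulls driven by $\xi$, and suppose that they have a trace $\gamma$. Let $g_t=\vphi(t,\cdot)-\xi(t)$ and $f_t=g_t^{-1}$. The map $f_t$ extends continuously to $\lin\HH$, with $f_t(0)=\gamma(t)$ and $f_t(\R)\subset\gamma([0,t])\cup\R$. A point of $K(t)$ that lies on $\gamma$ is visited by time $t$.

For $s<t$, the increments of $\xi$ on $[s,t]$ generate the hull $K(s,t)=g_s(K(t)\sem K(s))$ and the map $f_{s,t}=g_s\circ f_t$. Let $a(s,t)$ and $b(s,t)$ be the extreme points of $\lin{K(s,t)}\cap\R$. Then $f_{s,t}$ maps the complement in $\R$ of an interval $[c(s,t),d(s,t)]$ onto $\R\sem[a(s,t),b(s,t)]$. The four numbers $|a|,|b|,|c|,|d|$, and $|f_{s,t}(x)-x|$ for real $x\notin[c,d]$, are bounded by a universal constant times
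\begin{equation}\label{size}
\sqrt{t-s}+\sup_{s\le u\le t}|\xi(u)-\xi(s)|;
\end{equation}
see \cite{Lawler}.

For real $x\ne0$, the {\it backward trajectory} from $(t,x)$ is the solution of
\begin{equation}\label{back}
x(s)=x+\xi(t)-\xi(s)-\int_s^t\frac{2\,du}{x(u)},\qquad s\le t,
\end{equation}
run until it hits $0$. Before that time, $f_s(x(s))=f_t(x)$. It survives on $[s,t]$ if $x\notin[c(s,t),d(s,t)]$.

Suppose $\xi/\sqrt\kappa$ is a Brownian motion. Then $|x(t-r)|/\sqrt\kappa$ is a Bessel process of dimension $1-4/\kappa$. By It\^o's formula, $S(x(t-r))$ solves (\ref{SDE}) with $B(r)=\xi(t)-\xi(t-r)$, until it hits $0$. Also, $c(s,t)$ and $d(s,t)$ have no atoms, being multiples of Bessel processes at a fixed time. The following is contained in Corollary 6.1 of \cite{dualityII}.

\begin{Proposition}\label{notR}
For a standard chordal SLE$(\kappa)$ process and fixed $s<t$, a.s.\ $f_{s,t}(x)\in\HH$ for all $x\in(c(s,t),d(s,t))$.
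\end{Proposition}

The next proposition is the main theorem of \cite{BBC}.

\begin{Proposition}\label{BBC}
Let $\alpha\in(0,1/2)$, and let $B$ be a multiple of a Brownian motion. For each initial value, $dU=\nu|U|^\alpha dB$ has a strong solution that spends zero time at $0$. Pathwise uniqueness holds among solutions that spend zero time at $0$.
\end{Proposition}

Let $U$ be this solution with $B(r)=\xi(t)-\xi(t-r)$ and $U(0)=S(x)$. We write
$$Y^{t,x}(s)=S^{-1}(U(t-s)).$$
Two such solutions coincide after they meet, so $Y^{t,x}\le Y^{t,x'}$ a.s.\ when $x\le x'$. The process $U$ is a Brownian motion under a strictly increasing time-change, so it takes both signs near each of its zeros. For $s<t$, $Y^{t,x}(s)$ has a density.

\vskip3mm
Now we recall what we need from imaginary geometry with parameter $\kappa'$. Let $\PP$ be the law of the Gaussian free field (GFF) $h$ on $\HH$ whose counterflow line $\gamma$ from $0$ to $\infty$ is a standard SLE$(\kappa)$ trace. For $C=(C_r,C_l)$ with $C_r,C_l\ge1/2$, let $\PP^{v,C}$ be the law for which $\gamma$ is an SLE$(\kappa;C_r(\kappa-4),C_l(\kappa-4))$ trace started from $(0;v^+,v^-)$. We call $\PP^{v,C}$ {\it generic} if $v^-<0<v^+$, and {\it degenerate} if $v^\pm=0^\pm$. The force points are never swallowed. We write $V^\pm(t)$ for their images under $g_t$.

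Under $\PP^{v,C}$, let $\eta$ be the flow line from $\infty$ whose angle is midway between the angles of the two boundaries of $\gamma$. We stop it when it hits $\R$, and call it the {\it middle line}. The family of all these pairs $(\gamma,\eta)$ is invariant under dilations and under $z\mapsto-\lin z$.

\begin{Proposition}\label{IG}
\begin{enumerate}
\item[(i)] The curves $\gamma$ and $\eta$ are determined by $h$, and $\eta$ is a simple curve of type SLE$(\kappa';\vec\rho)$. In the degenerate case it runs in $\HH$ from $\infty$ to $0$, and $W(\eta)$ has the law in Theorem \ref{main}(iii). In the generic case the law of its end point is equivalent to Lebesgue measure on $(v^-,v^+)$.
\item[(ii)] The trace $\gamma$ contains $\eta$ and first visits its points in reverse order. In particular, once $\eta$ has hit $K(t)$, it stays in $\lin{K(t)}$.
\item[(iii)] Fix $t>0$. Let $N(t)$ record $\xi$ on $[0,t]$ and the field on $K(t)$. Let $h_t$ be the field on $\HH\sem K(t)$, transported to $\HH$ by $g_t$. Given $N(t)$, $h_t$ has law $\PP^{V(t),C}$. Its counterflow line is $g_t(\gamma(t+\cdot))$, and its middle line is the image of $\eta$ stopped on hitting $K(t)\cup\R$. Under $\PP$, $h_t$ is independent of $N(t)$ and has law $\PP$.
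\item[(iv)] If $\Omega$ is a neighborhood in $\HH$ of $[c(0,t),d(0,t)]$, then the restriction of $h$ to $K(t)\cup f_t(\Omega)$ is a function of $N(t)$ and $h_t|_\Omega$, and the function is the same for all these laws. The law of $N(t)$ under a generic $\PP^{v,C}$ is equivalent to its law under $\PP$ conditioned on $\lin{K(t)}\cap\R\subset(v^-,v^+)$.
\end{enumerate}
\end{Proposition}

Part (i) comes from Theorems 1.1--1.3 of \cite{IG1}. The weights of a flow line are affine in its angle, and the two extreme angles give Proposition \ref{boundary}. In the generic case the total weight on each of $(v^-,0)$ and $(0,v^+)$ is $\frac34\kappa'-3$, which lies in $(\frac{\kappa'}2-4,\frac{\kappa'}2-2)$. The statement on the end point then follows from Proposition 2.3 of \cite{dualityII} by Girsanov's theorem. Part (ii) is Lemma 5.7 of \cite{IG1}, extended in Section 7 there. Parts (iii) and (iv) are the Markov property and local absolute continuity of the GFF at the local set $K(t)$; see \cite{SS} and Section 3 of \cite{IG1}.

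For $s<t$ we write $N(s,t)$ for the variable $N(t-s)$ of the field $h_s$. It is a function of $N(t)$.

We will also use {\it germ triviality} (\cite{IG1}, Section 3): the $\sigma$-algebras generated by a GFF on the $\eps$-neighborhoods of a closed subset of the boundary decrease to a trivial $\sigma$-algebra as $\eps\downarrow0$.

The last proposition concerns the flow lines of the same angle as $\eta$ that start from rational points of $\HH$. We call them {\it interior lines}.

\begin{Proposition}\label{interior}
\begin{enumerate}
\item[(i)] An interior line, or $\eta$, stopped on leaving a relatively open set that contains its starting point, is determined by the field on that set. For an interior line and a set compactly contained in $\HH$, the rule does not depend on the boundary data.
\item[(ii)] Two interior lines do not cross.
\item[(iii)] Almost surely, for each open subarc of $\eta$ and each open set $D$ containing it, some interior line merges into this subarc without leaving $D$, and follows $\eta$ afterwards.
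\end{enumerate}
\end{Proposition}

Parts (i) and (ii) are in Theorems 1.2, 1.7 and 1.9 of \cite{IG4}, together with \cite{IG1}. For (iii), condition on $\eta$ and fix a point on one side of the subarc. By Section 3 of \cite{IG4}, at each small scale an interior line merges into $\eta$ within that scale with probability bounded below. By germ triviality, this happens at infinitely many scales.

\section{Erasure and a Singular Diffusion}\label{Erasure}
Let $\gamma$ be a standard chordal SLE$(\kappa)$ trace and $B(r)=\xi(T)-\xi(T-r)$. Extend $\xi$ to negative times as a two-sided Brownian motion.

We define stopping times $r_j$ of $B$, with $r_0=0$. Given $r_j$, let $s_j=T-r_j-\delta$, $a_j=a(s_j,s_j+\delta)$ and $b_j=b(s_j,s_j+\delta)$. Start backward trajectories from $(s_j,a_j)$ and $(s_j,b_j)$, and let $T-r_{j+1}$ be the time at which the later of the two hits $0$. We call $[r_j,r_{j+1}]$ the $j$-th cycle. By the strong Markov property, the cycles are i.i.d.

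\begin{Lemma}\label{renewal}
Almost surely the times produced by (\ref{rule}) are exactly the numbers $T-r_j$ with $r_j<T$. If $s_j>0$, then $f_{s_j}(a_j)$ and $f_{s_j}(b_j)$ lie on $P_j$.
\end{Lemma}
{\bf Proof.} Suppose $t_j=T-r_j$. If $s_j\le0$, then $P_j$ contains $0$ and both constructions end. So assume $s=s_j>0$.

The increments of $\xi$ on $[s,t_j]$ are Brownian, so they generate a trace $\beta$, and $P_j=f_s(\beta)$. The set $\beta\cap\R$ is contained in $[a_j,b_j]$ and contains both end points. Let $\sigma=T-r_{j+1}$. If $\sigma<0$, then one trajectory survives down to time $0$. In that case $P_j$ meets $\R$, and again both constructions end.

Suppose $\sigma>0$. Let $u$ be rational with $0<s-u<\sigma$. Neither trajectory survives on $[s-u,s]$, so $a_j$ and $b_j$ lie in $[c(s-u,s),d(s-u,s)]$. They are a.s.\ not end points, since the end points are independent of $(a_j,b_j)$ and have no atoms. By Proposition \ref{notR}, $f_{s-u,s}([a_j,b_j])\subset\HH$. Hence $P_j\subset\HH\sem K(s-u)$. So $P_j$ avoids $\R$ and $\gamma([0,\sigma))$.

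On the other hand, let $x\in\{a_j,b_j\}$ be the point whose trajectory survives until $\sigma$. For every $s'\in(\sigma,s)$ we have $f_s(x)=f_{s'}(x(s'))\in\gamma([0,s'])\cup\R$. Thus $f_s(x)\in\gamma([0,\sigma])$, and $t_{j+1}=\sigma$. $\Box$

\vskip3mm
Let $X^-(r)$ and $X^+(r)$ be the positions at time $T-r$ of the two trajectories of the current cycle. We set them equal to $0$ before they start and after they hit $0$. Let
$$U^\delta=S(X^-)+S(X^+).$$

\begin{Lemma}\label{limit}
As $\delta\to0$, $U^\delta$ converges uniformly on $[0,T]$, in probability, to the solution $U$ of (\ref{SDE}) that starts from $0$ and spends zero time at $0$. Moreover, $\{r_j\}\cap[0,T]$ converges in probability, in the Hausdorff metric, to the zero set of $U$ in $[0,T]$.
\end{Lemma}
{\bf Proof.} Let $n$ be the number of cycles that begin before time $T$. A trajectory started from a small $x$ survives for time $T$ with probability at least $c|x|^\nu$, and $(a_j,b_j)$ scales like $\sqrt\delta$. So each cycle is longer than $T$ with probability at least $c\delta^{\nu/2}$, and
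\begin{equation}\label{count}
\EE[n]\le C\delta^{-\nu/2}.
\end{equation}
Let $m=\max_{j<n}(b_j-a_j)$. By Wald's identity, $\EE[m^2]\le C\delta\,\EE[n]\to0$, because $\nu<2$.

While both trajectories are alive, (\ref{back}) shows that $X^+-X^-$ decreases in $r$. So during that time both are bounded by $m$ in absolute value. It follows that
\begin{equation}\label{approx}
U^\delta(r)=J(r)+\int_0^r\big(\nu|U^\delta|^\alpha+e\big)\,dB,\qquad |e|\le Cm^{\nu-1},
\end{equation}
where $J$ is the sum of the jumps $S(a_j)+S(b_j)$ made so far. These jumps are i.i.d.\ with variance $C\delta^\nu$, and they are symmetric by reflection. By Doob's inequality and (\ref{count}),
$$\EE\Big[\sup_{r\le T}J(r)^2\Big]\le C\delta^{\nu/2}.$$
Since $\alpha<1$, (\ref{approx}) shows that the pairs $(B,U^\delta)$ are tight, with continuous limits. By convergence of stochastic integrals \cite{KP}, every limit solves (\ref{SDE}).

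We check that a limit spends zero time at $0$. The total time during which no trajectory is alive is at most $n\delta$, which tends to $0$ in mean. The Green function of a trajectory killed at $0$ is $c(x\wedge y)^\nu y^{1-\nu}$ for $x,y>0$. So a trajectory from $x$ spends expected time at most $C|x|^\nu\eps^{2-\nu}$ in $(-\eps,\eps)$. Summing over the cycles with (\ref{count}) gives at most $C\eps^{2-\nu}$, uniformly in $\delta$. On $\{m<\eps\}$, these times include all remaining times at which $|U^\delta|<\eps^\nu$. Letting $\delta\to0$ and then $\eps\to0$ proves the claim.

By Proposition \ref{BBC}, $(B,U^\delta)$ converges in law to $(B,U)$, and $U$ is a function of $B$. Hence $U^\delta\to U$ in probability.

Finally, pass to a subsequence along which $U^\delta\to U$ and $m\to0$ a.s. Since $U^\delta(r_j)=0$, every limit point of the $r_j$ is a zero of $U$. Conversely, $U$ takes both signs near each of its zeros. Within one cycle, $|U^\delta|\le2m^\nu$ until one trajectory dies, and $U^\delta$ does not change sign afterwards. So for small $\delta$ a cycle must end near each zero of $U$. $\Box$

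\begin{Theorem}\label{erasure}
For a standard chordal SLE$(\kappa)$ trace, $\eta_T^\delta$ converges uniformly, in probability, to the function $\eta_T$ of Theorem \ref{standard}. For $t<t'$, the distance $|\eta_T(t)-\eta_T(t')|$ is at most the diameter of $\gamma([t,t'])$. For each $t\in[0,T)$, a.s.
\begin{equation}\label{formula}
\eta_T(t)=f_t(Y^{T,0}(t)).
\end{equation}
\end{Theorem}
{\bf Proof.} We work along a subsequence on which Lemma \ref{limit} holds a.s. By Lemma \ref{renewal}, $\{t_j\}\to Z$ in the Hausdorff metric. Since $\gamma(t_{j+1})\in P_j$, we have $\max_j|\gamma(t_{j+1})-\gamma(t_j)|\to0$. Thus
\begin{equation}\label{gap}
\gamma(u)=\gamma(v)\quad\mbox{whenever } u<v \mbox{ are consecutive points of } Z.
\end{equation}
This gives the bound on $|\eta_T(t)-\eta_T(t')|$.

Let $t^\delta\to t$, and suppose that the smallest $t_j\ge t^\delta$ tends to $z$. Then $z\in Z$, and $(t,z)$ contains no point of $Z$. By (\ref{gap}), $\gamma(z)=\eta_T(t)$. This proves uniform convergence.

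For fixed $t<T$, a.s.\ $U(T-t)\ne0$. So for small $\delta$ exactly one trajectory is alive at time $t$, and its position $x^\delta$ tends to $Y^{T,0}(t)$. By Lemma \ref{renewal}, $f_t(x^\delta)$ lies on the piece $P_j$ that contains $\eta^\delta_T(t)$. Now (\ref{formula}) follows from the continuity of $f_t$. $\Box$

\begin{Corollary}\label{erasure2}
Under a degenerate law, $\eta_T^\delta$ converges uniformly in probability to a limit $\eta_T$. The bound of Theorem \ref{erasure} holds, and so does (\ref{formula}) for $t\in(0,T)$.
\end{Corollary}
{\bf Proof.} Fix $s>0$. By Girsanov's theorem, the law of the increments of $\xi$ on $[s,T]$ is absolutely continuous with respect to the Brownian law. So $Y^{T,0}$ is defined on $[s,T]$, and Theorem \ref{erasure} applies to the trace generated by these increments. The image under $f_s$ of the $\delta$-erasure of this trace agrees with $\eta_T^\delta$ on $(s+\delta,T]$. This gives the result on $[2s,T]$.

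For $t\le2s$, the distance from $\eta_T^\delta(t)$ to $\gamma([0,2s])$ is at most the largest diameter of a piece $P_j$. Letting $s\to0$ completes the proof. $\Box$

\section{The Middle Flow Line}\label{Middle}
Under $\PP^{v,C}$, let $O(t)$ be the first point of $\eta$ in $K(t)\cup\R$. Let $X(t)\in\R$ be the limit of $g_t$ along $\eta$ at that point, so that $O(t)=f_t(X(t))$. By Proposition \ref{IG}, for $t>0$,
\begin{equation}\label{density}
\mbox{given } N(t), \mbox{ the law of } X(t) \mbox{ is equivalent to Lebesgue measure on } (V^-(t),V^+(t)).
\end{equation}
The goal of this section is to show that $S(X)$, read backwards, solves (\ref{SDE}).

\begin{Lemma}\label{entrance}
(i) Let $s<t$. If $X(t)\notin[c(s,t),d(s,t)]$, then $X(s)=f_{s,t}(X(t))$. Otherwise $X(s)\in[a(s,t),b(s,t)]$. Hence $X$ is continuous, and it satisfies (\ref{back}) on every interval on which it does not vanish.

(ii) The map $t\mapsto O(t)$ is a continuous monotone parametrization of the reversal of $\eta$.
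\end{Lemma}
{\bf Proof.} (i) In the first case, $\eta$ hits $K(s)\cup\R$ at the moment when it hits $K(t)\cup\R$. In the second case, $g_s(\eta)$ reaches $\lin{K(s,t)}$, and by Proposition \ref{IG}(ii) it stays there until it hits $\R$. The remaining statements follow from (\ref{size}).

(ii) Monotonicity is clear. Right-continuity holds because $K(t)=\bigcap_{t'>t}K(t')$. A point of $\eta$ strictly between $O(t)$ and $O(t^-)$ would lie on $\gamma$ and in $K(t)\sem\bigcup_{s<t}K(s)$. Only $\gamma(t)$ can have this property, so $O$ is left-continuous. Finally, every point of $\eta$ lies in $\lin{K(t)}$ for large $t$. $\Box$

\vskip3mm
The next lemma says that after entering a hull, $\eta$ remembers only its entrance point. It also says that the way in which $\eta$ continues does not depend on the force points.

\begin{Lemma}\label{forget}
For each $t>0$ there is a measurable function $\Phi_t(N,x)$, nondecreasing and right-continuous in $x\in\R$, such that under every generic law, a.s.
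$$X(0)=\Phi_t(N(t),X(t)).$$
It is unique for $\PP$-a.e.\ $N$, and it is covariant under dilations and under reflection.
\end{Lemma}
{\bf Proof.} Take two generic laws, possibly equal. Fix a value $N$ of $N(t)$ that is typical for both, and write $[c,d]$ for $[c(0,t),d(0,t)]$. For $i=1,2$, let $\pi^i$ be the conditional law of $(x^i,y^i)=(X(t),X(0))$ given $N(t)=N$. We claim that
\begin{equation}\label{order}
\pi^1\otimes\pi^2\,\big(x^1<x^2,\ y^1>y^2\big)=0.
\end{equation}
By Lemma \ref{entrance}(i), we need only consider $x^1,x^2\in(c,d)$.

Let $\Omega_\eps$ be the $\eps$-neighborhood of $[c,d]$ in $\HH$. Near $[c,d]$ the two conditional laws of $h_t$ have the same boundary data. So for small $\eps$ their restrictions to $\Omega_\eps$ are equivalent. The densities form a backward martingale as $\eps\downarrow0$, and by germ triviality they tend to $1$ in $L^1$.

We can therefore couple $h^1_t$ and $h_t^2$ as follows. First sample their restrictions to $\Omega_\eps$, so that they agree with probability tending to $1$. Then sample the rest of the two fields conditionally independently. For any event concerning $h^i_t$, the conditional probability given the restriction to $\Omega_\eps$ tends to a constant, again by germ triviality. Hence for all Borel sets $E_1,E_2$,
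\begin{equation}\label{product}
\mbox{Prob}\big((x^1,y^1)\in E_1,\ (x^2,y^2)\in E_2\big)\to\pi^1(E_1)\,\pi^2(E_2)\qquad(\eps\to0).
\end{equation}

Suppose the restrictions agree. By Proposition \ref{IG}(iv), the full fields $h^1$ and $h^2$ agree on the open set $D=K(t)\cup f_t(\Omega_\eps)$. The middle line $\eta^i$ lies in $D$ from shortly before its entrance into $K(t)$ until it hits $\R$. By Proposition \ref{interior}(iii), a final arc of $\eta^i$, beginning before the entrance, is part of an interior line of $h^i$ that stays in $D$. By Proposition \ref{interior}(i), both of these interior lines are lines of $h^1$. So they do not cross.

If $x^1<x^2$, shorten the two final arcs so that their parts outside $K(t)$ are disjoint. Join their starting points to $\infty$ by disjoint paths in $\HH\sem K(t)$. We obtain two crosscuts of $\HH$ that do not cross, with the first to the left of the second. Thus $y^1\le y^2$.

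Now apply (\ref{product}) with $E_1=\{x<p,\ y>q\}$ and $E_2=\{x>p,\ y<q\}$, for rational $p$ and $q$. This proves (\ref{order}).

Take the two laws equal. Since $X(t)$ has no atoms, (\ref{order}) shows that $\pi^1$ is carried by the graph of a nondecreasing function. For two different laws, (\ref{order}) and (\ref{density}) show that the two functions agree a.e.\ where both are defined. Letting $v^\pm\to\pm\infty$ defines $\Phi_t(N,\cdot)$ on $\R$ for $\PP$-a.e.\ $N$, by Proposition \ref{IG}(iv). Uniqueness follows from (\ref{density}), and covariance follows from uniqueness. $\Box$

\vskip3mm
Apply Lemma \ref{forget} to the field $h_s$. For $0<s<t$, under any generic or degenerate law, we get
\begin{equation}\label{Xs}
X(s)=\Phi_{t-s}(N(s,t),X(t)).
\end{equation}

We now work under $\PP$, and define
$$X^x(s)=\Phi_{t-s}(N(s,t),x),\qquad 0\le s<t.$$
Under a generic law, the distribution of $(N(t),X(t))$ is equivalent to the restriction of $\PP\otimes dx$ to a certain set. These sets exhaust the whole space as $v^\pm\to\pm\infty$. So almost sure properties of $X$ pass to $X^x$. Thus, for a.e.\ $x$:
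\begin{itemize}
\item $X^x$ has a continuous version with $X^x(t)=x$, which satisfies (\ref{back}) where it does not vanish;
\item for fixed $s$, a.s.\ $X^x(s)\ne0$;
\item for fixed $r<s$, a.s.\ $X^x(r)=\Phi_{s-r}(N(r,s),X^x(s))$.
\end{itemize}
The variable $X^x(s)$ is a function of $h_s$, and $N(r,s)$ is independent of $h_s$. So $X^x$ is a Markov process in reversed time with respect to the filtration $\G_r=\sigma(h_{t-r})$. The process $B(r)/\sqrt\kappa$, where $B(r)=\xi(t)-\xi(t-r)$, is a Brownian motion in this filtration.

\begin{Lemma}\label{mean}
Let $M(x,t)=\EE[S(\Phi_t(N(t),x))]$. Then $M(x,t)=S(x)$ for all $x$ and $t$.
\end{Lemma}
{\bf Proof.} Write $\Phi_t(x)$ for $\Phi_t(N(t),x)$. By Lemma \ref{entrance}(i), $|\Phi_t(x)-x|$ is bounded by a constant times (\ref{size}). So $\Phi_t(x)$ has all moments, and
\begin{equation}\label{growth}
|M(x,t)|\le C(|x|^\nu+t^{\nu/2}).
\end{equation}
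By scaling, $M(x,t)=t^{\nu/2}\mu(x/\sqrt t)$ with $\mu$ nondecreasing and right-continuous. By reflection, $\mu(0^-)=-\mu(0^+)$. Let $\mu_0=\mu(0^+)\ge0$.

We first show that $\mu_0=0$. Let $q=\lim_{x\downarrow0}\PP(\Phi_\eps(x)<0)$. By scaling, $q$ does not depend on $\eps$. For a.e.\ $x$, the Markov property gives
$$\mu(x)=\EE[M(\Phi_\eps(x),1-\eps)].$$
Let $x\downarrow0$, and then $\eps\downarrow0$. On $\{\Phi_\eps(x)<0\}$ the integrand is at most $-(1-\eps)^{\nu/2}\mu_0$. On the complement it tends to $\mu_0$, and (\ref{growth}) gives uniform integrability. Hence
$$\mu_0\le(1-2q)\mu_0.$$

Suppose $\mu_0>0$. Then $q=0$. By monotonicity and reflection, $\Phi_t$ never changes the sign of its argument. By (\ref{Xs}), under a degenerate law $X(t)$ then has the same sign for all rational $t>0$. The event that this sign is positive is invariant under dilations. The degenerate GFF is ergodic under dilations, so this event has probability $0$ or $1$. This contradicts (\ref{density}), and so $\mu_0=0$.

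From $\mu_0=0$ and (\ref{growth}) we get
\begin{equation}\label{small}
\sup\{|M(y,u)-S(y)|:|y|\le\eps^{1/3},\ 0<u\le t\}\to0\qquad(\eps\to0).
\end{equation}
Away from $0$ we use the backward trajectory. Its image under $S$, stopped at $0$, is a martingale. If $|y|>\eps^{1/3}$, then by (\ref{size}) the probability that $y\in[c(0,\eps),d(0,\eps)]$ decays faster than any power of $\eps$. So
\begin{equation}\label{large}
|M(y,\eps)-S(y)|\le C(1+|y|^\nu)\,\eps^2,\qquad|y|>\eps^{1/3}.
\end{equation}

Now let $\eps=t/n$ and $y_k=X^x(t-k\eps)$. Let $\tau$ be the first $k$ with $|y_k|\le\eps^{1/3}$ or $k=n$. Summing (\ref{large}) gives $\EE[S(y_\tau)]=S(x)+O(\eps)$. By the Markov property, $M(x,t)=\EE[M(y_\tau,t-\tau\eps)]$, where $M(\cdot,0)=S$. Using (\ref{small}) and letting $n\to\infty$, we get $M(x,t)=S(x)$ for a.e.\ $x$. By monotonicity it holds for all $x$. $\Box$

\begin{Theorem}\label{flowSDE}
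Fix $s<t$. Under $\PP$, for a.e.\ $x$, a.s.\ $X^x(s)=Y^{t,x}(s)$. Consequently, under every generic or degenerate law, for $0<s<t$, a.s.
$$X(s)=Y^{t,X(t)}(s).$$
\end{Theorem}
{\bf Proof.} Let $U(r)=S(X^x(t-r))$. By Lemma \ref{mean} and the Markov property, $U$ is a continuous $(\G_r)$-martingale. It satisfies (\ref{SDE}) on the intervals where it does not vanish. So the local martingale
$$U-U(0)-\int\nu|U|^\alpha dB$$
has quadratic variation carried by $\{U=0\}$. Neither $\langle U\rangle$ nor the quadratic variation of the integral charges this set. Hence the local martingale is zero, and $U$ solves (\ref{SDE}).

Since $U(r)\ne0$ a.s.\ for each $r$, $U$ spends zero time at $0$. Proposition \ref{BBC} gives the first statement. The second follows from (\ref{Xs}), (\ref{density}) and absolute continuity. $\Box$

\section{Duality}\label{Duality}
\no{\bf Proof of Theorem \ref{standard}.} The convergence is Theorem \ref{erasure}. By (\ref{formula}) at $t=0$, we have $\eta_T(0)\in\R$.

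Fix $t\in(0,T)$. The variable $x=Y^{T,0}(t)$ has a density and is independent of $\xi|_{[0,t]}$. By (\ref{formula}) and pathwise uniqueness,
$$\eta_T(s)=f_s(Y^{t,x}(s))\quad\mbox{for rational } s\le t.$$
Under a generic law, Theorem \ref{flowSDE} shows that $O(s)$ is the same function of $(\xi|_{[0,t]},X(t))$. The law of $(\xi|_{[0,t]},x)$ is absolutely continuous with respect to a mixture of the laws of $(\xi|_{[0,t]},X(t))$ over generic laws with $v^\pm=\pm n$, $n\ge1$. The same is therefore true of $\eta_T|_{[0,t]}$ and $O|_{[0,t]}$.

By Lemma \ref{entrance}(ii), $\eta_T|_{[0,t]}$ is then a monotone parametrization of a simple arc. By \cite{Beffara} and Girsanov's theorem, each non-degenerate subarc has dimension $1+\kappa'/8=1+2/\kappa$.

Finally, let $t\uparrow T$. We have $\eta_T(t)\in\gamma([0,t])\cup\R$ by (\ref{formula}). On the other hand, Proposition \ref{notR} shows that $\gamma(T)\in\HH\sem K(t)$ for all $t<T$. So the whole curve is simple. $\Box$

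\vskip3mm
To let $T\to\infty$ we need one more lemma. Let ${\cal N}=\bigvee_T\sigma(N(T))$.

\begin{Lemma}\label{determined}
Under a degenerate law, $\eta$ is $\cal N$-measurable.
\end{Lemma}
{\bf Proof.} The curve $\eta$ starts at $\infty$ and stays in $\lin{K(\infty)}$. By Proposition \ref{interior}(i), it is determined by the field on any neighborhood of $\lin{K(\infty)}\cup\{\infty\}$ in the Riemann sphere.

The set $\lin{K(\infty)}$ is an increasing limit of local sets. So $\cal N$ determines the field on this set, and given $\cal N$ the field on the complement is a GFF. Under this conditional law, $\eta$ is measurable with respect to the field on every neighborhood of the boundary of the complement. By germ triviality it is deterministic. $\Box$

\vskip3mm
\no{\bf Proof of Theorem \ref{main}.} Part (i) is Corollary \ref{erasure2}. For the other parts, realize $\gamma$ as the counterflow line of a field with degenerate law. We will show that $\eta_T\to O$. By Lemma \ref{entrance}(ii) and Proposition \ref{IG}(i), this proves (ii) and (iii).

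Fix $s>0$, and for $T>s$ let
$$p_T=\mbox{Prob}\big(X(T)>0\,|\,N(T)\big).$$
By (\ref{density}), $p_T\in(0,1)$. By scaling, its law does not depend on $T$. Let $\psi=\arctan$, and put
$$A_T=\EE[\psi(X(s))\,|\,N(T)],\qquad D_T=\EE\big[\,|\psi(X(s))-A_T|\,\big|\,N(T)\big].$$
By Lemma \ref{determined} and martingale convergence, $A_T\to\psi(X(s))$ and $D_T\to0$ in $L^1$.

By Theorem \ref{flowSDE} and the monotonicity of $Y^{T,x}$ in $x$, we have $Y^{T,0}(s)\le X(s)$ on $\{X(T)>0\}$. The reverse inequality holds on $\{X(T)<0\}$. Since $Y^{T,0}(s)$ is a function of $N(T)$, it follows that
$$p_T\big(\psi(Y^{T,0}(s))-A_T\big)\le D_T,\qquad (1-p_T)\big(A_T-\psi(Y^{T,0}(s))\big)\le D_T.$$
Hence $Y^{T,0}(s)\to X(s)$ in probability. By (\ref{formula}) and the continuity of $f_s$, we get $\eta_T(s)\to O(s)$ in probability.

By Corollary \ref{erasure2}, all the curves $\eta_T$ have the modulus of continuity of $\gamma$ on each bounded interval. So the convergence is locally uniform. $\Box$

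\vskip3mm
The condition $C_r,C_l\ge1/2$ keeps $\gamma$ away from $\R$. For a standard trace we have followed the erasure only until it reaches $\R$. Putting $C_r=C_l=0$ formally in Theorem \ref{main} gives SLE$(\kappa';\frac34\kappa'-3,\frac34\kappa'-3)$. We conjecture, but have not proved, that the loop-erased percolation explorer of \cite{Kennedy} converges to the case $\kappa=6$ of this curve, namely SLE$(8/3;-1,-1)$.

\end{document}
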